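# On Breathers for Analytic Perturbations of Klein–Gordon Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We construct real analytic nonlinearities $f$, not of sine-Gordon type, for which $u_{tt}-\Delta u+f(u)=0$ has a nonstationary, time-periodic, exponentially localized solution. They exist in every space dimension. In dimensions one, two and three they can be taken arbitrarily close to the $\phi^4$ nonlinearity in any $C^N$ norm.*

## 1. Introduction

In [10] Dimassi, Guillot and Ralston derived effective Hamiltonians by making the slow variable independent and solving, order by order, with the Fredholm alternative. Here we use their method for the equation
$$u_{tt}-\Delta u+f(u)=0,\qquad x\in\mathbb R^d.\tag{1}$$
A breather is a real, nonstationary, time-periodic solution of finite energy. For $d=1$ and $f=\sin u$ there are explicit breathers. It is an old question, going back at least to [5], whether any other smooth $f$ has one, apart from rescalings of the sine. The results of [2], [9], [12], [14] and [19] support the belief that none does. To our knowledge no example with smooth $f$ was known for $d\ge2$. In §3 we construct examples with real analytic $f$ for every $d$.

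A two-scale expansion gives a solution of (1) up to errors $\mathcal O(\epsilon^N)$. It need not approximate a breather, because every harmonic above the first radiates. In [10] the obstruction from the Fredholm alternative is absorbed by the choice of the effective Hamiltonian. We have one obstruction for each harmonic, and we absorb them all by the choice of $f$. This is possible because a rapid oscillation of $f$ radiates mainly from the points where level sets of $u$ touch characteristics, and it can be tuned to act on a single harmonic.

To keep $f$ analytic, we must do this with an arbitrarily small loss of analyticity. For that reason we work in complex domains whose edges pass exactly through the complex points of tangency.

## 2. Preliminaries

We start from a family of nonlinearities
$$f_\epsilon(u)=u-qu^2-\epsilon^3g(u/\epsilon,\epsilon),\qquad q\in\mathbb R.$$

**Assumption A.** *The function $g(U,\epsilon)$ is real analytic on $\mathbb R^2$, and $g(0,\epsilon)=g_U(0,\epsilon)=0$.*

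Set $\omega=\sqrt{1-\epsilon^2}$, $y=\epsilon x$, $\tau=\omega t$ and $u=\epsilon U(y,\tau)$. For $f(u)=f_\epsilon(u)-\epsilon^3p(u/\epsilon)$, equation (1) becomes
$$\Phi(U,p):=\mathcal LU-\epsilon^{-1}qU^2-g(U,\epsilon)-p(U)=0,\tag{2}$$
where $\mathcal L=-\Delta_y+\epsilon^{-2}(\omega^2\partial_\tau^2+1)$.

Our unknowns will be functions of $r=|y|$ and $\tau$. They are even in each variable and $2\pi$-periodic in $\tau$, and at complex points they satisfy $F(\bar r,\bar\tau)=\overline{F(r,\tau)}$. We write $F=\sum_{n\ge0}F_n(r)\cos n\tau$. On the $n$-th harmonic $\mathcal L$ acts as $-\Delta-\lambda_n^2$, where
$$\lambda_0=i/\epsilon,\qquad\lambda_1=i,\qquad\lambda_n=\epsilon^{-1}\sqrt{n^2\omega^2-1}\quad(n\ge2).$$
Put $\gamma=\epsilon/\omega$. For small $\epsilon$ and $n\ge2$,
$$\gamma\lambda_n=n-\nu_n\ \text{ with }0<\nu_n<1,\qquad \lambda_{n+1}-\lambda_n\ge1/\gamma.\tag{3}$$

The effective equation for the first harmonic will be
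$$-\Delta Q+Q=G(Q),\qquad G(a)=\frac56q^2a^3+\frac1\pi\int_0^{2\pi}g(a\cos\tau,0)\cos\tau\,d\tau.\tag{4}$$

**Assumption B.** *Equation (4) has a positive radial solution $Q$ which tends to zero at infinity and has $Q'<0$ for $r>0$. The operator $L=-\Delta+1-G'(Q)$ has no radial null function in $L^2$.*

**Remark 1.** *There are two basic examples.*

*(a) Let $f_0(u)=u-qu^2-q_3u^3+\mathcal O(u^4)$ be real analytic on $\mathbb R$. We can take $f_\epsilon=f_0$ for all $\epsilon$, and then $G(a)=(10q^2+9q_3)a^3/12$. If $10q^2+9q_3>0$ and $d\le3$, Assumption B is the known existence and nondegeneracy of the ground state of the cubic Schrödinger equation, [15], [6]. The $\phi^4$ nonlinearity $(\phi^3-\phi)/2$, with $\phi=1+u$, has $10q^2+9q_3=18$.*

*(b) For $q=0$ and $g=\frac43U^3-\frac15U^5$ we have $G(a)=a^3-a^5/8$. By [16], for $d\ge2$ and $0<\mu<3/16$ the equation $-\Delta Q+Q=Q^3-\mu Q^5$ has a positive decreasing radial solution vanishing at infinity, whose linearization has no radial null function. So Assumption B holds for every $d\ge2$.*

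## 3. Main Result

**Theorem.** *Suppose that Assumptions A and B hold, and let $N\in\mathbb N$. For every sufficiently small $\epsilon>0$ there is a real analytic function $p$ on $\mathbb R$ with*
$$p(0)=p'(0)=0,\qquad\|p\|_{C^N(\mathbb R)}\le\epsilon^N,$$
*such that (1), with $f(u)=f_\epsilon(u)-\epsilon^3p(u/\epsilon)$, has a real analytic, radial breather of period $2\pi/\omega$. It satisfies*
$$|u(x,t)-\epsilon Q(\epsilon x)\cos\omega t|\le C\epsilon^2e^{-\epsilon|x|/2},$$
*and all its derivatives decay exponentially in $x$.*

By Remark 1, analytic nonlinearities with breathers therefore exist in all dimensions. For $d\le3$ they approximate every $f_0$ of Remark 1(a) in every norm $C^N(\mathbb R)$. If $f_0$ is the $\phi^4$ nonlinearity, then $f$ grows cubically, so it is not of sine-Gordon type.

**Proof.** The proof has six steps. Constants may depend on $N$, but not on $\epsilon$, which is always small.

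### Step 1. The two-scale expansion

Multiplication by $2q\cos\tau$ has a matrix $(C_{nm})$ in the basis $\cos n\tau$, with nonzero entries only for $|n-m|=1$. Let $A$ have the entries $C_{nm}/(m^2-n^2)$ in those positions, and zero elsewhere. These entries are $\mathcal O(1/\langle n\rangle)$, and
$$[\partial_\tau^2,A]=2q\cos\tau,\qquad A(\cos\tau)=q\left(1-\tfrac13\cos2\tau\right).$$

For $p=0$ equation (2) reads
$$(\partial_\tau^2+1)U=\epsilon qU^2+\epsilon^2\left(\Delta U+\partial_\tau^2U+g(U,\epsilon)\right).$$
Substitute $U=\sum\epsilon^jU_j$. By the Fredholm alternative, the equation for $U_j$ is solvable exactly when its right side has no first harmonic. It then determines $U_j$ up to a term $a_j(r)\cos\tau$. We take
$$U_0=Q\cos\tau,\qquad U_1=\tfrac12Q^2A(\cos\tau)+a_1\cos\tau.$$
The condition at order $\epsilon^2$ is (4). Define the operator
$$W_0=2qU_1+g_U(U_0,0)+2qU_0QA.$$
The formula for $A(\cos\tau)$ gives
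$$\big(W_0(a\cos\tau)\big)_1=G'(Q)a.\tag{5}$$

For $j\ge1$ the condition at order $\epsilon^{j+2}$ does not involve $a_{j+1}$, since $\cos^2\tau$ has no first harmonic. It involves $a_j$ through $U_j$, and through the term $Qa_jA(\cos\tau)$ in $U_{j+1}$. By (5) it says that $La_j$ is a known radial function. Assumption B lets us solve for $a_j$.

On the real axis $Q$ and the $a_j$ are $\mathcal O(e^{-3r/4})$, together with their derivatives. They are analytic at $r=0$ by elliptic regularity. By their ordinary differential equations they extend to a strip about the real axis, with the same decay. Write $\rho=\operatorname{Re}r$. Then $U^*=\sum_{j\le N}\epsilon^jU_j$ is holomorphic on a set
$$\mathcal N=\{|\operatorname{Im}r|<c,\ |\operatorname{Im}\tau|<c\},$$
and on this set
$$|\Phi(U^*,0)|\le C\epsilon^{N-1}e^{-3|\rho|/4}.\tag{6}$$

### Step 2. The complex domains

Let $\ell=-Q'/Q$. We have $Q''(0)<0$, since otherwise $Q$ would be constant by uniqueness for (4). Hence there is $r_0>0$ with $\ell'>0$ on $[0,2r_0]$. Fix closed intervals $I_0,I_1,I_2,I_3\subset(0,2r_0)$ centered at $r_0$, each in the interior of the next. Put $r_1=\min I_3$.

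Fix a large integer $k$ depending only on $d$. Let $\sigma_0=\epsilon^{10}$ and $\sigma_0/2\le\sigma\le\sigma_0$. We consider smooth functions $U$ on $\mathcal N$, not necessarily holomorphic, which have the symmetries of §2 and satisfy
$$|\partial^\alpha(U-U^*)|\le\sigma_0^{3k}e^{-|\rho|/2},\qquad|\alpha|\le k.\tag{7}$$
All estimates in Steps 2–5 are uniform in $U$ and $\sigma$.

The function $\varphi=r-\gamma\tau$ is constant on one family of characteristics of $\mathcal L$. These touch the level sets of $U$ where $\gamma\partial_rU+\partial_\tau U=0$, the derivatives being the complex ones. For $r$ in a fixed complex neighborhood of $I_3$, the implicit function theorem gives a solution
$$\tau=\tau_*(r)=-\gamma\big(\ell(r)+\mathcal O(\epsilon)\big).$$
Define $S$ on a fixed complex neighborhood of $Q(I_3)$, and then $\Theta$, by
$$S\big(U(r,\tau_*(r))\big)=r-\gamma\tau_*(r),\qquad\Theta=S\circ U.$$
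Thus $S=Q^{-1}+\mathcal O(\epsilon)$. These expansions hold in $C^{k-2}$.

For each $\rho\in I_3$ there is one point $(r,\tau_*(r))$ with $\operatorname{Re}r=\rho$ and $\operatorname{Im}\varphi=\sigma$. At that point
$$\operatorname{Im}r=(1-b)\sigma,\qquad\operatorname{Im}\tau=-b\sigma/\gamma,\qquad b=b(\rho)=\gamma^2\big(\ell'(\rho)+\mathcal O(\epsilon)\big).$$
We leave $b$ unchanged on $I_2$. With a fixed cutoff we join it to the constant $\epsilon^2$ outside $I_3$, and we extend it evenly. Then $b$ is everywhere comparable to $\epsilon^2$. Set
$$\begin{aligned}
D&=\{|\operatorname{Im}r|<(1-b(\rho))\sigma,\ |\operatorname{Im}\tau|<b(\rho)\sigma/\gamma\},\\
K&=\{a:\operatorname{Re}S(a)\in I_0,\ \operatorname{Im}S(a)=\pm\sigma\},\\
\Omega&=\{|\operatorname{Im}a|<\tfrac12\}\setminus\{a:\operatorname{Re}S(a)\in I_1,\ \sigma\le|\operatorname{Im}S(a)|\le2\sigma_0\}.
\end{aligned}$$
We call $(U,\sigma)$ *admissible* if (7) holds and $U$ is holomorphic near $\overline D$. We assume this until Step 6.

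The function $\operatorname{Im}\tau_*$ is monotone in $\operatorname{Im}r$. So the points of tangency with $\rho\in I_2$ and $|\operatorname{Im}\varphi|\le\sigma$ lie in $\overline D$. It follows that $S$ is holomorphic near $\{\operatorname{Re}S\in I_1,\ |\operatorname{Im}S|\le\sigma\}$, and that
$$\Theta=\varphi,\qquad d\Theta=d\varphi\qquad\text{at these points of tangency.}\tag{8}$$

**Lemma 1.** *At points of $D$ where $\operatorname{Re}\Theta\in I_1$ one has $|\operatorname{Im}\Theta|<\sigma$. In particular $U(D)\subset\Omega$.*

*Proof.* For $\rho\ge0$, real $\tau\in[-\pi,\pi]$ and $|\kappa|,|\kappa'|\le1$, let
$$m=\sigma^{-1}\operatorname{Im}\Theta\big(\rho+i\kappa(1-b)\sigma,\ \tau-i\kappa'b\sigma/\gamma\big).$$
By symmetry it suffices to show that $m<1$ when $\kappa<1$. Taylor's formula gives, in $C^2$,
$$m=\kappa(1-b)\Theta_r(\rho,\tau)-\kappa'(b/\gamma)\Theta_\tau(\rho,\tau)+\mathcal O(\sigma).$$
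In the limit $\epsilon=0$ we have $Q(\Theta)=Q(\rho)\cos\tau$, so
$$\Theta=\rho+\frac{\tau^2}{2\ell(\rho)}+\mathcal O(\tau^4),\qquad\Theta_r=\frac{\ell(\rho)}{\ell(\Theta)}.\tag{9}$$
Fix a small $\tau_1>0$. Since $\ell$ is increasing, $m\le1-c$ for $|\tau|\ge\tau_1$.

For $|\tau|\le\tau_1$ we have $\rho\in I_2$. There $m$ is strictly increasing in $\kappa$ and, by (9), uniformly concave in $\tau$. Put $\kappa=1$, and let $m_*(\kappa')$ be the maximum of $m$ over $|\tau|\le\tau_1$. It is attained at a point $\tau=\mathcal O(\epsilon)$.

For $\kappa'=1$, (8) shows that the point of tangency is a critical point with value $1$. Hence $m_*(1)=1$, and $m_*(-1)=1$ by evenness in $\tau$. Finally,
$$m_*''=m_{\kappa'\kappa'}-m_{\kappa'\tau}^2/m_{\tau\tau}\ge c\epsilon^2-C\sigma>0.$$
Thus $m_*\le1$ on $[-1,1]$. ∎

### Step 3. The Fredholm alternative for $\mathcal L$

Let $r_\kappa(\rho)=\rho+i\kappa(1-b(\rho))\sigma$ and $\mu_n(\rho)=e^{nb(\rho)\sigma/\gamma}$. For $s=0,1$ let $Z^s$ be the real Banach space of holomorphic functions on $D$ which have the symmetries of §2 and finite norm
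$$|F|_s^2=\sup_{|\kappa|<1}\sum_n\langle n\rangle^{2s}\int_0^\infty|F_n(r_\kappa)|^2\mu_n^2\,|r_\kappa|^{d-1}e^\rho\,d\rho.$$
By Parseval's formula, $|F|_0$ is equivalent to the supremum of the weighted $L^2$ norms of $F$ on the slices $r=r_\kappa$, $\operatorname{Im}\tau=\kappa'b\sigma/\gamma$. Also $|F|_1$ is equivalent to $|F|_0+|\partial_\tau F|_0$. So a holomorphic function which is bounded together with its $\tau$-derivative acts boundedly on $Z^1$ by multiplication. The operator $A$ is bounded from $Z^0$ to $Z^1$.

Let $R=(1-\Delta)^{-1}$. For $n\ge2$ define the real numbers
$$B_nF=\lambda_n^{d/2}e^{\sigma\lambda_n}\int_{-\pi}^{\pi}\int_{\mathbb R^d}F\,e^{i\lambda_ny_1-in\tau}\,dy\,d\tau.$$

**Lemma 2.** *One has $\|BF\|_{\ell^2}\le C\epsilon^{-1/2}|F|_1$. If $F\in Z^0$ and $BF=0$, then $\mathcal Lw=F$ has a solution with $w_1=RF_1$ and*
$$|w-w_1\cos\tau|_1+\epsilon|Q'\partial_rw|_0\le C\epsilon|F|_0.$$
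*Moreover, if $\|F_1\|_{\mathbb R}$ denotes the weighted norm on the real axis,*
$$|RF_1|_0\le C\|F_1\|_{\mathbb R}+C\sigma|F_1|_0.\tag{10}$$

*Proof.* Fix $n$. Put $\lambda=\lambda_n$, $\tilde F=r^{(d-1)/2}F_n$ and $\tilde w=r^{(d-1)/2}w_n$. Let $j$ and $H^\pm$ be $\sqrt{\lambda r}$ times the Bessel and Hankel functions of order $d/2-1$ at $\lambda r$. For $\rho>0$ set
$$\tilde w(r)=\frac{i\pi}{2\lambda}\left(H^+(r)\int_0^rj\tilde F+j(r)\int_r^\infty H^+\tilde F\right).\tag{11}$$
The resulting $w_n$ solves the $n$-th equation and is regular at $0$. It is therefore even and holomorphic on the strip $|\operatorname{Im}r|<(1-b)\sigma$.

We use two standard bounds. If $\lambda r$ and $\lambda r'$ lie in the closed upper half-plane and $|r'|\le2|r|$, then
$$|j(r')H^+(r)|\le Ce^{\operatorname{Im}\lambda r'-\operatorname{Im}\lambda r}.$$
If $\lambda>0$, $\rho\ge0$ and $|\lambda r|\ge\frac12$, then $|H^\pm(r)|\le Ce^{\mp\lambda\operatorname{Im}r}$. Differentiating (11) costs a factor $|\lambda|+|r|^{-1}$ in these bounds, and the term $|r|^{-1}$ is absorbed by $Q'$. So it suffices to estimate $w$ itself.

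Let $n\ge2$. If $r$ is in the strip and $r'$ is on its upper edge, (3) gives
$$e^{\lambda(\operatorname{Im}r-\operatorname{Im}r')}\frac{\mu_n(\rho)}{\mu_n(\rho')}\le Ce^{\lambda(\operatorname{Im}r-(1-b(\rho))\sigma)}\le C.\tag{12}$$
Integrals along the edges are understood as limits $\kappa\to\pm1$, with Fatou's lemma for the sum over $n$.

Suppose first that $\rho\le r_1$, where $b$ is constant. By symmetry we may assume $\operatorname{Im}r\ge0$. In (11) we take the first path along the real axis and then vertically. We take the second vertically to the upper edge and then along that edge.

If $\rho\ge r_1$, we use $B_nF=0$, which means $\int_0^\infty j\tilde F=0$, to write
$$\tilde w(r)=\frac{i\pi}{4\lambda}\left(H^-(r)\int_r^\infty H^+\tilde F-H^+(r)\int_r^\infty H^-\tilde F\right).$$
The first path goes vertically to the upper edge and then along it. The second does the same with the lower edge.

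In both cases (12) and its reflection give
$$\lambda\mu_n|\tilde w(r)|\le C\sigma\int_{-1}^1\mu_n|\tilde F(r_\kappa(\rho))|\,d\kappa+C\sum_{\kappa=0,\pm1}\int_{(\rho-r_1)_+}^\infty\mu_n(\rho')|\tilde F(r_\kappa(\rho'))|\,d\rho'.$$
Since $\lambda\ge cn/\epsilon$, the inequalities of Minkowski and Young give the required estimate for these harmonics.

For $n=0,1$ we take the first path in (11) as before. The second follows the curve $r_\kappa$ through $r$ until its real part is $\rho+\sigma$, goes vertically to the real axis, and continues along that axis. The kernel is $\mathcal O(|\lambda|^{-1}e^{-|\lambda||\rho-\rho'|})$, and the nonreal pieces have length $\mathcal O(\sigma)$. This gives the estimate for $n=0$, and (10).

It remains to estimate $B$. Up to a constant, $B_nF=\lambda^{1/2}e^{\sigma\lambda}\int_0^\infty j\tilde F$. If $\lambda\sigma\le1$, we use the Schwarz inequality on the real axis. If $\lambda\sigma>1$, we write the integral as $\operatorname{Re}\int_0^\infty H^+\tilde F$, and move the path to the imaginary axis followed by the upper edge. Since $F_n$ is real on the imaginary axis, the first piece is purely imaginary. On the second piece $e^{\sigma\lambda}|H^+|\le C\mu_n$, and the Schwarz inequality applies again. ∎

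### Step 4. Corrections to the nonlinearity

**Lemma 3.** *There is a linear map from real sequences $c=(c_m)_{m\ge2}\in\ell^2$ to functions $h$, real on the real axis, with the following properties.*

*(a) $h$ is holomorphic on $\{|\operatorname{Im}a|<1\}\setminus K$, and $h(0)=h'(0)=0$. For $|\operatorname{Im}a|\le\frac34$,*
$$|h^{(i)}(a)|\le C_i\|c\|\big(1+\operatorname{dist}(a,K)^{-i-1}\big).$$

*(b) $|h(U)|_0\le C\|c\|$ and $|R(h(U)_1)|_0\le C\epsilon\|c\|$.*

*(c) $\|B(h(U))-\beta c\|\le C\epsilon\|c\|$, where $\beta>0$ is independent of $\epsilon$.*

*Proof.* Fix a smooth function $\chi\ge0$, not identically zero, supported in the interior of $I_0$. Let $\tilde\chi$ be an almost analytic extension of $\chi$, supported in a thin fixed rectangle over $I_0$. On $\Pi=\{\operatorname{Im}S\le\sigma\}$ put
$$E_m(a)=e^{i\pi d/4}\,\tilde\chi(S(a)-i\sigma)\,e^{-i\lambda_m(S(a)-i\sigma)}.$$
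Let $K_+$ be the arc of $K$ on which $\operatorname{Im}S=\sigma$, oriented as part of $\partial\Pi$. With $\vartheta(a)=a^2/(1+a^2)$, define
$$C_m(a)=\frac1{2\pi i}\int_{K_+}\frac{E_m(a')\,da'}{a'-a},\qquad h(a)=\vartheta(a)\sum_mc_m\left(C_m(a)+\overline{C_m(\bar a)}\right).$$

The frequencies $\lambda_m$ are separated by at least $1$. Hence $P(\theta)=\sum c_me^{-i\lambda_m\theta}$ has $L^2$ norm $\mathcal O(\|c\|)$ on each horizontal unit segment in $\operatorname{Im}\theta\le0$. This proves (a).

The function $S$ is holomorphic near $K_+$ and bounded in $C^{k-2}$. So $\bar\partial E_m$ is an amplitude of size $\mathcal O(\lambda_m)$, vanishing to high order on $K_+$, times an exponential of modulus $e^{-\lambda_m(\sigma-\operatorname{Im}S)}$. Put $l=2d+10$. For large $k$ it follows that $\bar\partial E_m=\mathcal O(\lambda_m^{-l})$ in $C^{l+1}(\Pi)$. The Cauchy–Pompeiu formula gives
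$$C_m=1_\Pi E_m+Y_m,\tag{13}$$
where $Y_m=\mathcal O(\lambda_m^{-l})$ in $C^l$ up to either side of $K_+$. By Lemma 1, $U(\overline D)$ meets $K_+$ only from the side of $\Pi$.

We turn to (b). The terms $Y_m$ contribute $\mathcal O(\epsilon\|c\|)$ to $|h(U)|_0$. The function $P(\theta)/(\theta-i)$ has norm $\mathcal O(\|c\|)$ in the Hardy space $H^2$ of the lower half-plane. So the vertical maximal function $P^*$ of $P$ has norm $\mathcal O(\|c\|)$ in $L^2(I_0)$. By Lemma 1,
$$\Big|\sum c_mE_m(U)\Big|\le CP^*(\operatorname{Re}\Theta).$$
On each slice of $D$, $\operatorname{Re}\Theta$ is uniformly a submersion on the compact set where it belongs to $I_0$. This proves the first estimate in (b).

For the second, note that $P=P_1'$, where $P_1$ has local $L^2$ norms $\mathcal O(\epsilon\|c\|)$. On the real set $\{\Theta\in I_0\}$ choose a vector field $X$ with $X\Theta=1$. Since $\Theta_\tau\ne0$ where this set meets $r=0$, we can take the $\partial_r$ component of $X$ to vanish for small $r$. Write $P(\Theta-i\sigma)=X[P_1(\Theta-i\sigma)]$ and integrate by parts in $\tau$. On the real axis this gives
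$$h(U)_1=\partial_rV_1+V_0,$$
where $V_0$ and $V_1$ have weighted $L^2$ norms $\mathcal O(\epsilon\|c\|)$, and $V_1$ is supported in a fixed compact subset of $(0,\infty)$. Insert this in (11) with $n=1$, and integrate by parts on the real pieces of the paths. The nonreal pieces contribute $\mathcal O(\sigma\|c\|)$. This proves (b).

For (c) we estimate the matrix
$$M_{nm}=2\operatorname{Re}B_n\big((\vartheta C_m)(U)\big).$$
Regard $U$ as a function of $y\in\mathbb C^d$ through $r^2=y\cdot y$, and now write $\varphi=y_1-\gamma\tau$. Let
$$\Gamma=\{\operatorname{Im}y=(1-b)\sigma e_1,\ \operatorname{Im}\tau=-b\sigma/\gamma\},\qquad b=b(\operatorname{Re}r).$$
Since $b$ is constant near $0$, the implicit function theorem shows that $\Gamma$ is a smooth graph over the real space, of size $\mathcal O(\sigma)$ together with its derivatives.

We have $|\operatorname{Im}r|\le|\operatorname{Im}y|$. So $\Gamma$ lies over $\overline D$, as do the graphs obtained by multiplying the right sides of its equations by $\kappa\in[0,1]$. Stokes' theorem moves the integral defining $B_n$ to $\Gamma$. There $\operatorname{Im}\varphi=\sigma$, and by (3)
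$$M_{nm}=2\lambda_n^{d/2}\operatorname{Re}\int_\Gamma(\vartheta C_m)(U)\,e^{i\lambda_n\operatorname{Re}\varphi}e^{-i\nu_n\tau}\,dy\,d\tau.$$
The derivatives of $U$ on $\Gamma$ are uniformly bounded and decay exponentially. For $U-U^*$ this follows from (7), by the chain rule where $|r|\ge\sigma/4$ and by Cauchy's inequalities in $r^2$ elsewhere.

We insert (13). Integration by parts in $\operatorname{Re}y_1$ shows that $Y_m$ contributes $\mathcal O(\lambda_n^{d/2-l}\lambda_m^{-l})$. The term $E_m$ has the phase
$$\lambda_n\operatorname{Re}\varphi-\lambda_m(\Theta-i\sigma),$$
whose imaginary part is nonnegative by Lemma 1. Write $y=(y_1,y')$. In the limit $\epsilon=0$, $d\Theta$ is a positive multiple of $dy_1$ only on the segment $y_1>0$, $y'=0$, $\tau=0$. Outside a small fixed neighborhood of this segment, the gradient of the phase is at least $c(\lambda_n+\lambda_m)$ in size. By nonstationary phase ([13], Theorem 7.7.1), that region contributes $\mathcal O((\lambda_n+\lambda_m)^{-2})$.

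Near the segment we use the coordinates $s=\operatorname{Re}\varphi$ and $z=\operatorname{Re}(y',\tau)$ on $\Gamma$. The phase is
$$(\lambda_n-\lambda_m)s-\lambda_m\Psi(s,z),\qquad\Psi=\Theta-\varphi.$$
By the choice of $b$, $\Gamma$ contains a curve $z=z_*(s)$ of points of tangency. By (8), $\Psi$ and $d\Psi$ vanish on this curve. By (9), the Hessian of $\Psi$ in $z$ there is
$$\operatorname{diag}(1/s,\dots,1/s,1/\ell(s))+\mathcal O(\epsilon).$$

We apply stationary phase with complex phase ([13], Theorem 7.7.5) to the integral in $z$. This part of $M_{nm}$ becomes
$$2(\lambda_n/\lambda_m)^{d/2}\operatorname{Re}\int e^{i(\lambda_n-\lambda_m)s}\beta_{nm}(s)\,ds,$$
where $\beta_{nm}$ has support in a fixed interval and
$$\beta_{nm}(s)=(2\pi)^{d/2}\chi(s)\,\vartheta(Q(s))\,s^{(d-1)/2}\ell(s)^{1/2}+\mathcal O(\epsilon).$$
The derivatives of $\beta_{nm}$ of order at most $l$ are bounded. Indeed, after translating $z$ by $z_*(s)$, each factor $\lambda_m$ produced by $\partial_s$ comes with a factor vanishing to second order at $z=0$, and the same theorem applies.

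Let $\beta>0$ be twice the integral of the leading term of $\beta_{nm}$. For $n\ne m$ we integrate by parts in $s$, using (3) and $\lambda_n/\lambda_m\le C\langle n-m\rangle$. Altogether,
$$|M_{nm}-\beta\delta_{nm}|\le C\epsilon\langle n-m\rangle^{-2}.$$
Schur's test gives (c). ∎

### Step 5. The linearized equation

Suppose that $p$ is holomorphic on $\Omega$ and real on the real axis, with $|p'|+|p''|\le\epsilon$ on $\Omega$. The linearization of $\Phi$ at $(U,p)$ is
$$(v,h)\mapsto(\mathcal L-W)v-h(U),\qquad W=2q\epsilon^{-1}U+g_U(U,\epsilon)+p'(U).$$

**Lemma 4.** *For every $E\in Z^1$ there are $v\in Z^0$ and $c\in\ell^2$ such that, with $h$ from Lemma 3,*
$$(\mathcal L-W)v-h(U)=E,\qquad|v|_0+\epsilon^{1/2}\|c\|\le C|E|_1.$$

*Proof.* Let $F\in Z^1$. By Lemmas 2 and 3(c) there is a unique $c$, depending linearly on $F$, with $B(F+h(U))=0$. It satisfies $\|c\|\le C\epsilon^{-1/2}|F|_1$. Let $w$ be the solution of $\mathcal Lw=F+h(U)$ from Lemma 2, and put $TF=(RF_1)\cos\tau$. Lemmas 2 and 3(b) give
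$$|w-TF|_1+\epsilon|Q'\partial_rw|_0\le C\epsilon^{1/2}|F|_1.\tag{14}$$

As in [10], we remove the large part of the perturbation by an intertwining operator. From $[\partial_\tau^2,A]=2q\cos\tau$ we obtain
$$(\mathcal L-W)(I+\epsilon QA)=(I+\epsilon QA)\mathcal L-\tilde W,$$
where
$$\tilde W=W-2q\omega^2\epsilon^{-1}U_0+\epsilon WQA+\epsilon(\Delta Q+2Q'\partial_r)A.$$
Thus $\tilde W=W_0+2\epsilon AQ'\partial_r+\mathcal O(\epsilon)$, where the last term is an operator on $Z^1$. For $v=(I+\epsilon QA)w$, (14) now gives
$$(\mathcal L-W)v-h(U)=F+\epsilon QA\big(F+h(U)\big)-\tilde Ww=\big(I-W_0T+\mathcal O(\epsilon^{1/2})\big)F$$
in $Z^1$. It therefore suffices to invert $I-W_0T$ with a uniform bound.

Since $TF$ depends only on $F_1$, (5) reduces this to solving
$$F_1-G'(Q)RF_1=E_1.$$
On the real axis $G'(Q)R$ is compact on the weighted space of radial functions. By Assumption B and the Fredholm alternative, there is a unique solution there, with $\|F_1\|_{\mathbb R}\le C\|E_1\|_{\mathbb R}$.

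The function $RF_1$ satisfies the linear ordinary differential equation $L(RF_1)=E_1$, so it extends holomorphically to the strip. By Gronwall's inequality on vertical segments, its norm is finite when the supremum is restricted to $|\kappa|\le\kappa_0<1$. Estimate (10) holds for this restricted norm too. We absorb the term containing $\sigma$, and let $\kappa_0\to1$. This gives $|F_1|_0\le C|E_1|_0$. ∎

### Step 6. Iteration

We finish with Newton's method on shrinking domains. Put
$$\sigma_j=\tfrac12(1+2^{-j})\sigma_0,\qquad\delta_j=2^{-j}\epsilon^2\sigma_0,\qquad(U^{(0)},p^{(0)})=(U^*,0).$$
Suppose that $(U^{(j)},\sigma_j)$ is admissible, with associated sets $D_j$, $K_j$ and $\Omega_j$, and that $p^{(j)}$ satisfies the hypothesis of Step 5. Let $e_j=|\Phi(U^{(j)},p^{(j)})|_1$, the norm being taken on $D_j$. Lemma 4, with $E=-\Phi(U^{(j)},p^{(j)})$, gives $v_j$ and $h_j$.

Let $\zeta_j$ be a cutoff with the symmetries of §2. We take it equal to $0$ within distance $\delta_j$ of the complement of $D_j$, and equal to $1$ beyond distance $2\delta_j$, with derivatives of order $i$ bounded by $C_i\delta_j^{-i}$. Set
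$$U^{(j+1)}=U^{(j)}+\zeta_jv_j,\qquad p^{(j+1)}=p^{(j)}+h_j.$$
Below, $C_1$ and $C_2$ are exponents depending only on $d$. The mean value inequality and Cauchy's inequalities give
$$|\partial^\alpha(\zeta_jv_j)|\le\delta_j^{-C_1}e_j\,e^{-|\rho|/2},\qquad|\alpha|\le k.\tag{15}$$
Near $r=0$ one applies them to $r^dv_j$ and uses the maximum principle. By Lemma 3(a), $h_j$ and its first three derivatives are bounded by $\delta_j^{-C_1}e_j$ at points of $\{|\operatorname{Im}a|\le\frac34\}$ whose distance from $K_j$ is at least $\delta_j$.

Assume inductively that
$$e_i\le\delta_i^{C_2}\qquad(i\le j),\tag{16}$$
with $C_2$ large. By (15), $U^{(j+1)}$ satisfies (7).

Replacing $\sigma_j$ by $\sigma_{j+1}$ decreases both half-widths of $D$ by at least $c\epsilon2^{-j}\sigma_0$, which is much larger than $\delta_j$. Replacing $U^{(j)}$ by $U^{(j+1)}$ changes $S$ and these half-widths by $\mathcal O(\delta_j^2)$, by the implicit function theorem. Hence $\zeta_j=1$ near $\overline D_{j+1}$, and $(U^{(j+1)},\sigma_{j+1})$ is admissible.

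In the same way, since $I_0$ is in the interior of $I_1$, the distance from $\Omega_{j+1}$ to $K_i$ is at least $5\delta_i$ for each $i\le j$. So $p^{(j+1)}$ satisfies the hypothesis of Step 5.

At a point of $D_{j+1}$, Lemma 1 gives $U^{(j+1)}\in\Omega_{j+1}$. The segment from $U^{(j)}$ to $U^{(j+1)}$ therefore stays at distance at least $\delta_i$ from each $K_i$, and we can apply Taylor's formula along it. The constant and linear terms of $\Phi$ cancel by construction. Using (15) and $h_j'(0)=0$, we find that the remainder and its $\tau$-derivative are at most $\delta_j^{-2C_1-1}e_j^2e^{-|\rho|}$. Hence
$$e_{j+1}\le C\delta_j^{-2C_1-1}e_j^2.$$

Take $C_2\ge2C_1+1$ and put $x_j=\delta_j^{-C_2}e_j$. Then $x_{j+1}\le Cx_j^2$, while (6) gives $x_0\le C\epsilon^{N-1-12C_2}$. For large $N$ and small $\epsilon$ it follows that (16) holds for all $j$, and that $\sum e_j\le C\epsilon^{N-1}$.

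All the $D_j$ contain the set $\{|\operatorname{Im}r|,|\operatorname{Im}\tau|<\epsilon^2\sigma_0\}$. All the $K_j$ are at distance at least $c\sigma_0$ from $\mathbb R$. So $U^{(j)}$ and $p^{(j)}$ converge, on complex neighborhoods of their real domains, to holomorphic functions $U$ and $p$ with $\Phi(U,p)=0$. The estimates for $u$ follow from (7) and Cauchy's inequalities. By Lemma 3(a), $p(0)=p'(0)=0$ and
$$\|p\|_{C^i(\mathbb R)}\le C_i\,\epsilon^{N-2-10(i+1)}.$$
The order $N$ of the expansion can be taken as large as we wish, so the Theorem follows. ∎

**Remark 2.** *The function $f$ depends on $\epsilon$, and the proof makes it holomorphic only in a thin neighborhood of the real axis. We do not obtain a breather for a polynomial or entire $f$, such as the $\phi^4$ nonlinearity itself. Nor do we obtain a single $f$ with breathers for a whole interval of frequencies.*

## 4. Relations with Previous Work

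Formal expansions like that of Step 1 are well known for (1); see [8] for the $\phi^4$ model, [14] for general $f$, and [11] for higher dimensions. Segur and Kruskal, [19], argued that the $\phi^4$ expansion misses an exponentially small radiating tail. Lu, [17], constructed periodic solutions with exponentially small tails. Gomide, Guardia, Seara and Zeng, [12], computed the leading term of the obstruction for $d=1$. They proved that generic odd analytic nonlinearities have no small breathers of the usual single-bump form. There $f$ is fixed and the amplitude tends to zero. Our $f$ is chosen after the amplitude, so the two results are compatible.

The rigidity theorems for the sine-Gordon equation concern families of solutions. Kichenassamy, [14], singled out the sine by properties of the whole small-amplitude expansion. Birnir, McKean and Weinstein, [2], and Denzler, [9], studied the persistence of the family of sine-Gordon breathers under analytic perturbations. The conditions $B_nF=0$ are the counterparts of their first order conditions. For a family, these conditions are indexed by both the harmonic and the frequency, and they overdetermine $f$. For one breather they are indexed by the harmonic alone, and Lemma 3 shows that they can all be met.

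The earlier constructions known to us outside the sine-Gordon case give up one of the requirements of the Theorem. There are explicit breathers for the logarithmic nonlinearity, [4], and for $f=\operatorname{sgn}u$, [1], but these nonlinearities are singular at $u=0$. Blank, Chirilus-Bruckner, Lescarret and Schneider, [3], use coefficients periodic in $x$ to place the harmonics in spectral gaps. Scheider, [18], constructs periodic solutions of the cubic equation in $\mathbb R^3$ in a class which allows decay like $1/|x|$, too slow for finite energy.

The idea of tuning the potential to suppress radiation is present in the physics literature. In particular, Cyncynates and Giurgica-Tiron, [7], gave numerical evidence that in three dimensions such tuning can produce extremely long-lived solutions, and possibly exact ones. The Theorem shows that all the harmonics can be suppressed at once.

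From [10] we have taken the order-by-order use of the Fredholm alternative, the intertwining operator of Step 5, and the device of letting a free function absorb the obstruction. The added ingredients are the choice of that function through the tangency phase $S$, and the domains $D$ on which the choice can be made without loss of analyticity.
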